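# The Exact Power of Tests for Latent Geometry in Networks with Heterogeneous Degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well a random geometric graph on the sphere in $\mathbb R^d$ can be distinguished from a graph with the same edge probabilities and independent edges. The probabilities may differ from pair to pair. Under one trace condition, we show that the log-likelihood ratio reduces to a weighted count of signed triangles, and we obtain an asymptotically exact formula for the total variation distance. The formula holds for Chung–Lu weights of any profile once $d$ exceeds a fixed power of $\log n$, and it extends to scale-free networks whose hubs have degree far above $d$. For Chung–Lu weights we also construct a test that attains the optimal power without knowing the weights or the dimension.

## 1. Introduction

Latent space models explain the edges of a network by the proximity of unobserved feature vectors. As the dimension of these vectors grows, the dependence between edges weakens and eventually becomes invisible (Devroye et al., 2011). Bubeck et al. (2016) located this transition for dense graphs on the sphere, and much work since then has treated sparse graphs. That theory gives every pair of nodes the same edge probability. Observed networks have very unequal degrees, and their hubs create many triangles even when there is no geometry.

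In this work we let each pair $ij$ have its own probability $p_{ij}$, and we ask for the exact error of the best test. Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and put

$$a(p)=\frac{\phi(\Phi^{-1}(p))^2}{p(1-p)},\qquad \sigma^2=\frac1d\sum_{i<j<k}a(p_{ij})\,a(p_{jk})\,a(p_{ik}),$$

with $a(0)=a(1)=0$. For a large class of matrices $(p_{ij})$, we prove that the geometric law $P$ and the independent-edge law $Q$ satisfy

$$\mathrm{TV}(P,Q)=2\Phi(\sigma/2)-1+o(1).\tag{1.1}$$

The main task is to show that nothing beyond triangles helps. Hubs make this delicate, because the neighbors of a node with degree much larger than $d$ can almost determine its position. Our proof reveals all but polylogarithmically many coordinates of each latent vector. The edges that remain undecided split the nodes into clusters, each of which can still be rotated freely. These rotations bound the information in a cluster of any size by a sum over pairs of its nodes.

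In related work on equal edge probabilities, Brennan et al. (2020), Liu et al. (2022) and Hunter et al. (2026) made progress toward the conjectured threshold $d\asymp(np\log(1/p))^3$. Du et al. (2026a,b) proved it for polynomially growing average degree. Rácz and Richey (2019) found the limiting distance at the critical dimension for Wishart matrices, and Mao and Wee (2026) study optimal detection at critical thresholds for geometric graphs and kernel matrices. Brennan et al. (2021) treat partially observed Wishart matrices.

Less is known for unequal degrees. Michielan et al. (2022) use weighted triangles to detect geometry in fixed dimension. Friedrich et al. (2023) show that inhomogeneous graphs on the torus converge to the Chung–Lu model when $d\to\infty$ with $n$ fixed. These results do not give the optimal error under degree heterogeneity.

We use several known ideas. Signed triangles are due to Bubeck et al. (2016), and centering them with estimated degrees follows Jin et al. (2021). Bounding information by connection probabilities is the principle of information percolation (Polyanskiy and Wu, 2020; Abbe and Boix-Adserà, 2020). We also use Hellinger processes (Jacod and Shiryaev, 2003) and sample splitting.

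The next section defines the model and states the results. Section 3 works out examples, and Section 4 notes the limits of the results. The appendix contains the proofs.

## 2. The Weighted Triangle Test

Let $X_1,\dots,X_n$ be independent and uniform on the unit sphere in $\mathbb R^d$. Under $P$, the edge indicator $A_{ij}$ equals one when $\langle X_i,X_j\rangle$ exceeds a threshold, chosen so that $P(A_{ij}=1)=p_{ij}$. Under $Q$, the $A_{ij}$ are independent with the same means. All parameters may depend on $n$, and limits are taken as $n\to\infty$.

Let $q$ be the symmetric matrix with zero diagonal and entries $q_{ij}=\min(p_{ij},1-p_{ij})$. Put $L=\log(nd)$, and define

$$\omega(p)=\frac{\phi(\Phi^{-1}(p))}{p(1-p)},\qquad Z=\frac1{\sqrt d}\sum_{i<j<k}\ \prod_{e\in\{ij,jk,ik\}}\omega(p_e)(A_e-p_e).$$

Triangles with a deterministic edge are omitted. Under $Q$, the statistic $Z$ has mean zero and variance $\sigma^2$.

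**Theorem 2.1.** *There is an absolute constant $K$ such that (1.1) holds whenever*

$$1+\operatorname{tr}(q^4)\le d^{3/2}L^{-K}.\tag{2.1}$$

*If also $\sigma\to\sigma_0<\infty$, then $P$ and $Q$ are mutually contiguous, and under $Q$,*

$$\log\frac{dP}{dQ}=Z-\frac{\sigma^2}{2}+o_Q(1),\qquad Z\leadsto N(0,\sigma_0^2).\tag{2.2}$$

When $\sigma_0>0$, the test that rejects for $Z/\sigma>\Phi^{-1}(1-\alpha)$ is therefore asymptotically most powerful at level $\alpha$. Its power tends to $\Phi(\sigma_0-\Phi^{-1}(1-\alpha))$.

### 2.1. Degree-corrected models

For the usual models of degree heterogeneity, the trace condition can be dropped.

**Theorem 2.2.** *Fix $\epsilon>0$. Suppose there are $\theta_1,\dots,\theta_n\in[0,1]$ with*

$$\epsilon\,\theta_i\theta_j\le q_{ij}\le\theta_i\theta_j\qquad(i\ne j).$$

*Then (1.1) holds for all $d\ge(\log n)^{7K}$. If also $\sigma\to\sigma_0<\infty$, then (2.2) and contiguity hold.*

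This covers the Chung–Lu model $p_{ij}=\theta_i\theta_j$ for every weight sequence bounded away from one.

### 2.2. A test for unknown degrees

Suppose that $p_{ij}=\theta_i\theta_j$, with $\theta$ and $d$ unknown. Put each node independently in $V_1$, $V_2$ or $V_0$ with probabilities $\beta,\beta,1-2\beta$, where $\beta=1/\log n$. For $c=1,2$, let $D_i^{(c)}$ be the number of neighbors of $i$ in $V_c$, and let $M_c$ be twice the number of edges inside $V_c$. For $i,j\in V_0$, set

$$\hat p^{(c)}_{ij}=D_i^{(c)}D_j^{(c)}/\max(M_c,1).$$

Let $\tilde p_{ij}$ be the point of $[n^{-4},1/2]$ nearest to $\hat p^{(2)}_{ij}$, and let $\hat\omega_{ij}=\omega(\tilde p_{ij})$. Summing over $i<j<k$ in $V_0$, define

$$\hat U=\sum\hat\omega_{ij}\hat\omega_{jk}\hat\omega_{ik}\,(A_{ij}-\hat p^{(1)}_{ij})(A_{jk}-\hat p^{(2)}_{jk})(A_{ik}-\hat p^{(2)}_{ik}),\qquad \hat V=\sum a(\tilde p_{ij})a(\tilde p_{jk})a(\tilde p_{ik}).$$

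Each sum can be computed with one product of upper triangular matrices.

**Theorem 2.3.** *Assume $\max_i\theta_i^2\le1/2$, $d\ge(\log n)^{7K}$ and $\sigma\to\sigma_0\in(0,\infty)$. Then $\hat U/\sqrt{\hat V}$ converges in law to $N(0,1)$ under $Q$ and to $N(\sigma_0,1)$ under $P$.*

Thus this test has the same limiting power as the likelihood ratio test that knows all the parameters.

## 3. Examples

### 3.1. Equal probabilities and block models

If all $p_{ij}=p$, then $\sigma^2=\binom n3a(p)^3/d$. Since $a(p)\sim2p\log(1/p)$ as $p\to0$, Theorem 2.2 gives the threshold $(np\log(1/p))^3$ whenever $np$ exceeds a fixed power of $\log n$, together with the error in the critical window.

Theorem 2.2 also applies to degree-corrected block models $p_{ij}=\theta_i\theta_jB_{g_ig_j}$ with given labels $g_i$. The number of communities is arbitrary, provided the entries of $B$ lie in $[\epsilon,1-\epsilon]$.

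### 3.2. Scale-free networks

Fix $2<\tau<3$ and let $\gamma=1/(\tau-1)$. Take $w_i=(n/i)^\gamma$ and $p_{ij}=\min(1,w_iw_j/n)$. The average degree is bounded, while the largest degrees have order $n^\gamma$. Extend $a$ by zero on $[1,\infty)$, and put

$$C_\tau=\frac16\int_{(0,\infty)^3}a\big((xy)^{-\gamma}\big)\,a\big((yz)^{-\gamma}\big)\,a\big((xz)^{-\gamma}\big)\,dx\,dy\,dz.$$

**Theorem 3.1.** *The constant $C_\tau$ is finite and positive. For $d\ge(\log n)^{7K}$,*

$$\mathrm{TV}(P,Q)=2\Phi\left(\frac12\sqrt{\frac{C_\tau\,n^{3(3-\tau)/2}}{d}}\right)-1+o(1).$$

For $\tau\ge2.6$, the largest degrees exceed the critical dimension by a power of $n$.

## 4. Summary

For degree-corrected and scale-free networks, one weighted triangle count carries asymptotically all the evidence for high-dimensional spherical geometry. In the Chung–Lu model, estimating the degrees costs no power.

Our results do not cover dimensions below a large power of $\log n$. Condition (2.1) also excludes the critical regime of bipartite models, where there are no triangles and four-cycles are the natural statistic. We have not proved an analogue of Theorem 2.3 for the truncated probabilities of Section 3.2.

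## Appendix A. Proofs

Section A.1 derives the theorems from three lemmas. These are proved in Section A.2, using the elementary estimates in Section A.3.

We write $\Pi$ for a factor bounded by a fixed power of $L$. The power may change between occurrences but never depends on $K$. We take $K$ large enough that, under (2.1), each such factor is $o(d^{1/100})$. A quantity is *negligible* if it is $O(e^{-10L})$.

For finite measures, let $h(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. Then $\sqrt h$ is a metric, and $h$ cannot increase under a measurable map. Also, $h$ is subadditive over sums and mixtures of measures, and over products of probability measures.

### A.1. Proofs of Main Results

Assume (2.1), and put $\rho=(\operatorname{tr}q^4)^{1/4}\le d^{3/8}$. We may make every edge with $q_e<e^{-4L}$ deterministic. This changes $P$ and $Q$ by $o(1)$ in total variation, $\sigma^2$ by $o(1)$, and $Z$ by $o(1)$ in $L^2(Q)$.

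For each remaining random edge, set

$$a_e=a(p_e),\qquad z_e=\Phi^{-1}(1-q_e),\qquad \chi_e=\frac{A_e-p_e}{\sqrt{p_e(1-p_e)}}.$$

The Gaussian tail bounds give

$$z_e^2\le8L,\qquad q_e\lesssim\phi(z_e)\lesssim\sqrt L\,q_e,\qquad q_e\lesssim a_e\lesssim\min(1,Lq_e).\tag{A.1}$$

Let $R_e=A_e$ if $p_e\le1/2$, and $R_e=1-A_e$ otherwise. Then $R_e$ has mean $q_e$, and

$$R_{ij}=\mathbf 1\{\iota_{ij}\sqrt d\,\langle X_i,X_j\rangle\ge t_{ij}\}$$

for a sign $\iota_{ij}$ and a threshold $t_{ij}\ge0$.

Order the random edges arbitrarily, and fix $e=jk$. Let $P_s$ be the law of the edges preceding $e$, given $\langle X_j,X_k\rangle=s$. Summing over those $l$ for which both $jl$ and $kl$ precede $e$, define

$$S_e=\sum_l\sqrt{a_{jl}a_{kl}}\,\chi_{jl}\chi_{kl},\qquad I_e=\sum_la_{jl}a_{kl}.$$

Each triangle has one last edge, and $(q^2)_{jk}\le\rho^2$. Hence

$$\sum_ea_eI_e=d\sigma^2,\qquad I_e\lesssim L^2d^{3/4}.\tag{A.2}$$

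For a large absolute constant $C_0$, put

$$s_0=\sqrt{C_0L/d},\qquad \bar S_e=S_e\,\mathbf 1\{s_0|S_e|\le L^{-2}\}.$$

**Lemma A.1.** *Let $P,\tilde Q$ be laws of a finite binary sequence, where $\tilde Q$ has full support. Let $P_e,\tilde Q_e$ be the conditional laws of entry $e$ given the earlier entries, and let $\eta=\sum_e\mathbb E_Ph(P_e,\tilde Q_e)$. Then $\mathrm{TV}(P,\tilde Q)\le2\sqrt\eta+7\eta$.*

**Lemma A.2.** *For $|s|\le s_0$,*

$$\mathbb E_sS_e-\mathbb E_0S_e=(1+O(L^{-2}))\,sI_e,\qquad \mathbb E_0S_e^2\le(1+O(L^{-2}))I_e.$$

*The event $S_e\ne\bar S_e$ has probability $O(e^{-20L})$ under $P_s$ and under $Q$.*

**Lemma A.3.** *There are numbers $W_e\ge0$ with $\sum_eq_eW_e\to0$ such that, for $|s|\le s_0$,*

$$h(P_s,P_0)\le(1+O(L^{-2}))\frac{s^2I_e}4+W_e.$$

**Proof of Theorem 2.1.** By passing to subsequences, we may assume $\sigma\to\sigma_0\in[0,\infty]$. Suppose first that $\sigma_0<\infty$.

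*Step 1: $P_s$ is nearly linear in $s$.* Let $f$ and $g$ be the square roots of the mass functions of $P_s$ and $P_0$. We have

$$\mathbb E_s\bar S_e-\mathbb E_0\bar S_e=2\langle f-g,\bar S_eg\rangle+\langle(f-g)^2,\bar S_e\rangle.$$

Since $|s\bar S_e|\le L^{-2}$, expanding the square gives

$$\big\|f-g-\tfrac s2\bar S_eg\big\|^2\le(1+L^{-2})\,h(P_s,P_0)-\tfrac s2(\mathbb E_s\bar S_e-\mathbb E_0\bar S_e)+\tfrac{s^2}4\mathbb E_0\bar S_e^2.$$

Because $|S_e|\lesssim nL$, truncation changes the means negligibly. By Lemmas A.2 and A.3, the leading terms are $s^2I_e(\frac14-\frac12+\frac14)=0$. Using $\sqrt{1+x}=1+x/2+O(x^2)$, we obtain

$$\varepsilon_e:=\sup_{|s|\le s_0}h\big(P_s,(1+s\bar S_e)P_0\big)\lesssim\frac{I_e}{Ld}+W_e+e^{-10L}.\tag{A.3}$$

*Step 2: an explicit approximation to $P$.* Let $T=\langle X_j,X_k\rangle$ and $\bar T=T\mathbf 1\{|T|\le s_0\}$. Since $\bar T$ has mean zero, $\mathbb E(\bar T\mid A_e)=\kappa_e\chi_e$ with $\kappa_e=\mathbb E\bar T\chi_e$. Proposition A.4 gives

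$$\kappa_e=(1+O(L^{-2}))\sqrt{a_e/d}.$$

Also $|\kappa_e\chi_e\bar S_e|\le L^{-2}$. We can therefore define a law $\tilde Q$ by

$$\frac{d\tilde Q}{dQ}=\prod_e(1+\kappa_e\chi_e\bar S_e).$$

Let $\mu$ be the $P$-law of the edges preceding $e$. Let $u$ and $\tilde u$ be the conditional probabilities of $R_e=1$ given those edges, under $P$ and $\tilde Q$. Averaging over $T$ gives the following identities of measures:

$$u\mu=\mathbb E[R_eP_T],\qquad \tilde uP_0=\mathbb E[R_e(1+\bar T\bar S_e)P_0],$$

$$\mu=\mathbb E[P_T],\qquad P_0=\mathbb E[(1+\bar T\bar S_e)P_0].$$

Up to negligible terms, subadditivity gives $h(u\mu,\tilde uP_0)\le q_e\varepsilon_e$ and $h(\mu,P_0)\le\varepsilon_e$. Since $\tilde u\le(1+L^{-2})q_e\le0.6$, we have $h(P_e,\tilde Q_e)\lesssim(\sqrt u-\sqrt{\tilde u})^2$. By the triangle inequality,

$$\mathbb E_Ph(P_e,\tilde Q_e)\lesssim h(u\mu,\tilde u\mu)\lesssim q_e\varepsilon_e+e^{-10L}.$$

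By (A.1)–(A.3), the sum over $e$ is $O(\sigma^2/L)+o(1)$. Lemma A.1 now shows that $\mathrm{TV}(P,\tilde Q)\to0$.

*Step 3: the Gaussian limit.* We work under $Q$. Write $b_e=\sqrt{a_e/d}\,S_e$, so that $Z=\sum_eb_e\chi_e$ and $\mathbb E\sum_eb_e^2=\sigma^2$. We claim that $\sum_eb_e^2$ concentrates.

For a triangle $\Delta$, put $c_\Delta=d^{-1}\prod_{f\in\Delta}a_f$, and let $v_f=\sum_{\Delta\ni f}c_\Delta$. Then $\sum_fv_f=3\sigma^2$ and $v_f/q_f\lesssim L^3d^{-1/4}$.

In the expansion of $\sum_eb_e^2$, the off-diagonal terms are multiples of products of $\chi$ over four-cycles. These products are orthonormal, and each four-cycle arises from at most two edges $e$. This part thus has variance $O(\sum_fv_f^2)=o(1)$.

The diagonal terms are $c_\Delta\chi_f^2\chi_{f'}^2$, where $f,f'$ are the first two edges of $\Delta$. Distinct triangles share at most one edge, and $\mathbb E\chi_f^4\lesssim1/q_f$. The variance of this part is therefore at most a constant times

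$$\sum_f\frac{v_f^2}{q_f}+\sum_\Delta\frac{c_\Delta^2}{q_fq_{f'}}\lesssim\sigma^2\left(\frac{L^3}{d^{1/4}}+\frac{L^2}d\right)\to0.$$

This proves the claim.

Now let $y_e=\kappa_e\chi_e\bar S_e$. These are martingale differences bounded by $L^{-2}$. By the claim and Lemma A.2, their conditional variances sum to $\sigma^2+o_Q(1)$, and $\sum_ey_e=Z+o_Q(1)$. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1) gives $Z\leadsto N(0,\sigma_0^2)$.

The difference between $\sum_ey_e^2$ and the sum of the conditional variances has second moment $O(L^{-4}\sigma^2)$. Hence

$$\log\frac{d\tilde Q}{dQ}=\sum_e\log(1+y_e)=Z-\frac{\sigma^2}2+o_Q(1).$$

Step 2 transfers this expansion to $dP/dQ$, proving (2.2). Contiguity follows from Le Cam's first lemma. Finally,

$$\mathrm{TV}(P,Q)=\mathbb E_Q(1-dP/dQ)_+\to2\Phi(\sigma_0/2)-1.$$

*Step 4: the case $\sigma_0=\infty$.* Fix $M$, and set edge probabilities to zero one at a time until $\sigma\le M$. Each step changes $\sigma^2$ by at most $\max_fv_f=o(1)$. It also preserves (2.1) and cannot increase the total variation distance. Thus $\liminf\mathrm{TV}(P,Q)\ge2\Phi(M/2)-1$. Let $M\to\infty$. ∎

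**Proof of Theorem 2.2.** Put $\Lambda=\sum_i\theta_i^2$. Then $\rho\le\|q\|_F\le\Lambda$, and

$$\Lambda^3\le6\sum_{i<j<k}\theta_i^2\theta_j^2\theta_k^2+3\Lambda^2.$$

Since $a(p_{ij})\gtrsim q_{ij}\ge\epsilon\theta_i\theta_j$, it follows that

$$\Lambda\lesssim1+(d\sigma^2)^{1/3}.\tag{A.4}$$

The assumption on $d$ gives $L^K\lesssim d^{1/7}$. If $\sigma$ is bounded, then $\rho^4\lesssim d^{4/3}$, so (2.1) holds.

If $\sigma\to\infty$, fix $M$ and choose a minimal set of nodes whose induced model has $\sigma\ge M$. Removing one node makes $\sigma<M$ and decreases $\Lambda$ by at most one. By (A.4), the chosen model satisfies (2.1). Theorem 2.1 gives $\liminf\mathrm{TV}(P,Q)\ge2\Phi(M/2)-1$, and $M$ is arbitrary. ∎

**Proof of Theorem 2.3.** By (2.2) and Le Cam's third lemma, $Z/\sigma$ has the two stated limits. By contiguity, it suffices to prove under $Q$ that

$$\hat U=\sqrt d\,Z+o_Q(\sqrt d),\qquad \hat V=d\sigma^2+o_Q(d).\tag{A.5}$$

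All bounds below hold in probability. Here $d\lesssim n^3$, so $L\asymp\log n$. By (A.1) and (A.4), $d^{1/3}/L\lesssim\Lambda\lesssim d^{1/3}$.

Put $\Theta=\sum_i\theta_i\ge\Lambda$ and $\Theta_c=\sum_{i\in V_c}\theta_i$. Since $\beta\Theta\to\infty$, Chebyshev's inequality gives $\Theta_c\ge\beta\Theta/2$. Triangles that leave $V_0$ carry an expected fraction at most $6\beta$ of $\sigma^2$, so we may omit them from $Z$ and $\sigma^2$. Condition on the partition, and index vectors and matrices by $V_0$.

The errors $\zeta_i^{(c)}=D_i^{(c)}/\Theta_c-\theta_i$ are independent and centered, with variances at most $\theta_i/\Theta_c$. Thus $\|\zeta^{(c)}\|^2\le\Pi$. Also $M_c/\Theta_c^2=1+O_Q(1/\Theta_c)$. Therefore

$$E^{(c)}:=\hat p^{(c)}-\theta\theta^\top=\theta\zeta^{(c)\top}+\zeta^{(c)}\theta^\top+F^{(c)},\qquad\|F^{(c)}\|_F\le\Pi,\quad\|E^{(c)}\|_F\le\Pi\sqrt\Lambda.$$

We will use the inequality $\sum_{ijk}|B_{ij}B'_{jk}B''_{ik}|\le\|B\|_F\|B'\|_F\|B''\|_F$. On $[n^{-4},1/2]$, differentiation gives $|a'|\lesssim L$ and $\omega+|p\,\omega'|\lesssim\sqrt L$. The error in $\hat V$ is consequently at most $\Pi\Lambda^{5/2}=o(d)$. Moreover,

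$$p_e(\hat\omega_e-\omega(p_e))^2\lesssim L\big(|E^{(2)}_e|+n^{-4}\big).$$

Expand $\hat U$ using $A-\hat p^{(c)}=(A-p)-E^{(c)}$, and condition on the edges not contained in $V_0$. We group the terms by their number of centered factors.

- The terms with three centered factors differ from $\sqrt d\,Z$ by a centered variable of variance at most $\Pi\Lambda^{5/2}$.
- Those with two have variance at most $\Pi\Lambda\max_c\|E^{(c)}\|_F^2\le\Pi\Lambda^2$, since $\sum_lp_{il}p_{jl}\le\Lambda$.
- Those with one have variance at most $\Pi\max_c\|E^{(c)}\|_F^4\le\Pi\Lambda^2$.

The remaining term is $\langle E^{(1)},B\rangle$, where $B$ depends only on $\hat p^{(2)}$ and $\|B\|_F\le\Pi\Lambda$. The contribution of $F^{(1)}$ is at most $\Pi\Lambda$. The rest is $\zeta^{(1)\top}(B+B^\top)\theta$. Given $B$, this is centered with variance at most $4\|B\|_F^2\Lambda/\Theta_1\le\Pi\Lambda^2$.

The total error is at most $\Pi\Lambda^{5/4}=o(\sqrt d)$, proving (A.5). ∎

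**Proof of Theorem 3.1.** With $N=n^{(3-\tau)/2}$, we have $p_{ij}=\min\{1,(N^2/ij)^\gamma\}$. Thus $d\sigma^2/N^3$ is a Riemann sum for $C_\tau$, with a continuous integrand.

To control its tails, fix $b\in(1/2,\gamma)$. Then $a(p_{ij})\lesssim(N^2/ij)^b\mathbf 1\{ij>N^2\}$. The triples containing a given $i\le N$ contribute at most a constant times

$$(N/i)^{2b}\Big(\sum_{j>N^2/i}(N/j)^{2b}\Big)^2\lesssim N^2(N/i)^{2-2b}.$$

Hence triples with an index below $\epsilon N$ contribute $O(\epsilon^{2b-1}N^3)$. Among the others, triples with an index above $MN$ contribute $O_\epsilon(M^{1-2b}N^3)$. The same bounds hold for the integral. So $0<C_\tau<\infty$ and $d\sigma^2\sim C_\tau N^3$.

Next,

$$\rho^2\le\|q\|_F^2\le\sum_{ij>N^2}(N^2/ij)^{2\gamma}\lesssim N^2\log n.$$

If $d\gtrsim N^3$, then (2.1) holds and Theorem 2.1 applies. If $d=o(N^3)$, apply Theorem 2.2 to the nodes $2N\le i\le3N$, for which $\sigma^2\gtrsim N^3/d\to\infty$. ∎

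### A.2. Proofs of Auxiliary Results

**Proof of Lemma A.1.** Let $y_e=\sqrt{\tilde Q_e/P_e}-1$, evaluated at the observed entry. Under $P$, its conditional mean is $-h(P_e,\tilde Q_e)/2$, and its conditional second moment is at most $h(P_e,\tilde Q_e)$. Hence $\mathbb E\sum y_e^2\le\eta$ and $\mathbb E|\sum y_e|\le\sqrt\eta+\eta/2$.

Some $y_e$ is below $-1/2$ with probability at most $4\eta$. Otherwise $\log(1+y_e)\ge y_e-y_e^2$ for every $e$. Thus

$$\mathrm{TV}(P,\tilde Q)=\mathbb E_P\Big(1-\prod_e(1+y_e)^2\Big)_+\le4\eta+2\,\mathbb E\Big|\sum y_e\Big|+2\,\mathbb E\sum y_e^2.\qquad∎$$

For the next two proofs, use rotation invariance to fix

$$X_j=(1,0,\dots,0),\qquad X_k=(s,\sqrt{1-s^2},0,\dots,0).$$

For $l\notin\{j,k\}$, let $x_l\in\mathbb R^2$ be $\sqrt d$ times the first two coordinates of $X_l$. The pair $\mathbf R_l=(R_{jl},R_{kl})$ records whether $x_l$ lies in each of two half-planes. Their boundary lines meet at a point $c_l(s)$ satisfying

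$$|c_l(s)|^2=t_{jl}^2+t_{kl}^2+O(Ls_0)\qquad(|s|\le s_0).\tag{A.6}$$

Let $\pi_l=\mathrm{Bernoulli}(q_{jl})\otimes\mathrm{Bernoulli}(q_{kl})$. Edges that are deterministic or do not precede $e$ are ignored: for them we set $q=a=0$, $t=\infty$ and $R=0$.

**Proof of Lemma A.2.** By Proposition A.4, the four probabilities of $\mathbf R_l$ at $s=0$ equal those of $\pi_l$ up to a factor $1+O(L^2/d)$. By (A.6),

$$\frac1{2\pi}\mathbb P\big(|x_l|>|c_l(s)|\big)=(1+O(L^{-2}))\,\phi(z_{jl})\phi(z_{kl}).\tag{A.7}$$

Proposition A.5 then shows that passing from $0$ to $s$ changes $\operatorname{Cov}(A_{jl},A_{kl})$ by $(1+O(L^{-2}))\,s\,\phi(z_{jl})\phi(z_{kl})$. Summing over $l$ gives the first assertion.

By (A.1), this change is at most $\Pi/\sqrt d$ times each cell probability. Hence $\mathbb E_s\chi_{jl}^2\chi_{kl}^2=1+O(L^{-2})$. The summands of $S_e$ are independent under $P_s$, so $\operatorname{Var}_sS_e\le(1+O(L^{-2}))I_e$. Also $|\mathbb E_0\chi_{jl}\chi_{kl}|\lesssim(L^2/d)\sqrt{q_{jl}q_{kl}}$, whence $|\mathbb E_0S_e|\lesssim L^2I_e/d$. With (A.2), this proves the second assertion.

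Each summand is $O(L)$. By Bernstein's inequality, outside an event of probability $O(e^{-20L})$,

$$|S_e|\lesssim s_0I_e+\sqrt{LI_e}+L^2=o(L^{-2}/s_0).$$

The same argument applies under $Q$. ∎

**Proof of Lemma A.3.**

*Step 1: clusters.* Let $m=\lceil L^8\rceil$. For $l\notin\{j,k\}$, write

$$X_l=\big(\xi_l,\sqrt{1-r_l^2}\,Y_l\big),\qquad\xi_l\in\mathbb R^m,\quad r_l=|\xi_l|.$$

Here $Y_l$ is uniform on the sphere in $\mathbb R^{d-m}$ and independent of $\xi_l$. Call $r_l$ *typical* if $|dr_l^2/m-1|\le L^{-3}$. By chi-square tail bounds, all radii are typical outside an event of negligible probability. When they are,

$$|\langle X_l,X_{l'}\rangle-\langle Y_l,Y_{l'}\rangle|\le4m/d.$$

Call the pair $ll'$ *undecided* if $|\iota_{ll'}\langle Y_l,Y_{l'}\rangle-t_{ll'}/\sqrt d|\le4m/d$. By Proposition A.4 and (A.1), this has probability at most $\Pi q_{ll'}/\sqrt d$. The *clusters* are the components of the graph of undecided pairs. Inner products along a path are independent, by rotation invariance. Thus, for $l\ne l'$,

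$$\mathbb P(l,l'\text{ share a cluster})\le\sum_{\ell\ge1}(\Pi/\sqrt d)^\ell\,(q^\ell)_{ll'}.\tag{A.8}$$

Let $\mathcal F$ record all the $Y_l$ and, for each cluster $C$, the Gram matrix of $(\xi_l)_{l\in C}$. The law of this information does not depend on $s$. When the radii are typical, it determines every edge avoiding $j$ and $k$. Given $\mathcal F$, the families $(\xi_l)_{l\in C}$ are independent, and each is invariant under the orthogonal group of $\mathbb R^m$.

Let $h_C$ be the distance $h$ between the conditional laws of $(\mathbf R_l)_{l\in C}$ given $\mathcal F$, at $s$ and at $0$. Then

$$h(P_s,P_0)\le\mathbb E\Big[\mathbf 1\{\text{all radii typical}\}\sum_Ch_C\Big]+O(e^{-10L}).\tag{A.9}$$

Fix the $Y_l$ and typical radii $r_l$. We will prove

$$\mathbb E(h_C\mid Y,r)\le(1+O(L^{-2}))\frac{s^2}4\sum_{l\in C}a_{jl}a_{kl}+\frac\Pi d\,J_C,\qquad J_C=\sum_{\substack{l,l'\in C\\l\ne l'}}q_{jl}q_{kl'}.\tag{A.10}$$

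*Step 2: a crude bound for one cluster.* Reveal, in addition, $(x_l)_{l\in C}$ up to a common rotation of the plane. The rotation remains uniform. Let $h'$ be the resulting conditional distance.

Call $l$ *$j$-active* if $|x_l|>t_{jl}$, *$k$-active* if $|x_l|>t_{kl}$, and *active* if either holds. For a $j$-active node, the rotations giving $R_{jl}=1$ form its *$j$-arc*. Define $k$-arcs in the same way. Passing from $0$ to $s$ leaves the $j$-arcs fixed and shifts all $k$-arcs by one angle, of size at most $\delta=2s_0$.

If $l$ is $j$-active and $l'$ is $k$-active, let $g_{ll'}$ be the least distance at $s=0$ between an endpoint of the $j$-arc of $l$ and an endpoint of the $k$-arc of $l'$. Put $\psi_{ll'}=\delta^2/(\delta+g_{ll'})$. In all other cases put $\psi_{ll'}=0$. Proposition A.6 gives $h'\lesssim\sum_{l,l'}\psi_{ll'}$.

If $l$ is the only active node, then Proposition A.5 and (A.6) give $h'=0$ unless $|x_l|^2>t_{jl}^2+t_{kl}^2-1$. Let $\psi_l^*$ be $\psi_{ll}$ times the indicator of this inequality. In all cases,

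$$h'\lesssim\sum_l\psi_l^*+\sum_{l\ne l'}\big(\psi_{ll'}+\psi_{ll}\mathbf 1\{l'\text{ active}\}\big).\tag{A.11}$$

By Proposition A.7 and independence, the second sum has mean at most $\Pi J_C/d$ given $(Y,r)$.

Choose $o\in C$ maximizing $q_{jo}q_{ko}$. For $l\ne o$, we have $2q_{jl}q_{kl}\le q_{jo}q_{kl}+q_{jl}q_{ko}$. Hence $\sum_{l\ne o}\psi_l^*$ also has mean at most $\Pi J_C/d$.

Let $B$ be the event that no node of $C\setminus\{o\}$ is active. On $B^c$, the term $\psi_o^*$ is bounded by the second sum in (A.11). Therefore

$$\mathbb E(h'\mathbf 1_{B^c}\mid Y,r)\le\Pi J_C/d.\tag{A.12}$$

*Step 3: the sharp bound on $B$.* For $y\in\{0,1\}^2$, let $\nu_s(y)=\mathbb P_s(\mathbf R_o=y,\,B\mid\mathcal F)$. Subadditivity gives

$$h_C\le h(\nu_s,\nu_0)+\mathbb E(h'\mathbf 1_{B^c}\mid\mathcal F).$$

If $q_{jo}q_{ko}=0$, the first term vanishes. Assume otherwise.

Given $\mathcal F$, the vector $\xi_o$ is uniform on the sphere of radius $r_o$. So $\bar\nu(y)=\mathbb P_0(\mathbf R_o=y\mid\mathcal F)$ depends only on $r_o$. By Proposition A.4, $\bar\nu(y)=(1+O(L^{-2}))\pi_o(y)$, and (A.7) holds conditionally on $\mathcal F$. The event $B$ is invariant under rotations of the plane, so Proposition A.5 gives

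$$|\nu_s(y)-\nu_0(y)|\le(1+O(L^{-2}))\,|s|\,\phi(z_{jo})\phi(z_{ko})\le\frac\Pi{\sqrt d}\,\pi_o(y).$$

Call $C$ *quiet* if $\nu_0(y)\ge(1-L^{-2})\bar\nu(y)$ for all four values of $y$. This event is $\mathcal F$-measurable. For a quiet cluster,

$$h(\nu_s,\nu_0)\le(1+O(L^{-2}))\frac{s^2\phi(z_{jo})^2\phi(z_{ko})^2}4\sum_y\frac1{\pi_o(y)}=(1+O(L^{-2}))\frac{s^2a_{jo}a_{ko}}4.$$

For any cluster, $h'\lesssim\psi_o^*$ on $B$, so Proposition A.7 gives $h(\nu_s,\nu_0)\le\Pi q_{jo}q_{ko}/d$. Given $(Y,r)$, the event $B$ is independent of $\mathbf R_o$. By Markov's inequality,

$$\mathbb P(C\text{ not quiet}\mid Y,r)\le4L^2\,\mathbb P(B^c\mid Y,r)\le\Pi\sum_{l\in C\setminus\{o\}}(q_{jl}+q_{kl}).$$

The case that $C$ is not quiet thus contributes at most $\Pi J_C/d$ in expectation. Together with (A.12), this proves (A.10).

*Step 4: summation.* By (A.8)–(A.10), the asserted bound holds with

$$W_{jk}=\frac\Pi d\sum_{\ell\ge1}(\Pi/\sqrt d)^\ell\,(q^{\ell+2})_{jk}+O(e^{-10L}),$$

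where we may use the full matrix $q$. For $\ell\ge1$ we have $\operatorname{tr}q^{\ell+3}\le\rho^{\ell+3}$, and $\Pi\rho/\sqrt d\le1/2$. Hence, by (2.1),

$$\sum_eq_eW_e\le\Pi\rho^4d^{-3/2}+o(1)\le\Pi L^{-K}+o(1)\to0.\qquad∎$$

### A.3. Proofs of Technical Results

**Proposition A.4.** *Let $U$ be uniform on the unit sphere in $\mathbb R^D$, where $D\ge L^8$. Let $x$ be $\sqrt D$ times its first one or two coordinates. On $|x|^2\le2C_0L$, the density of $x$ is $1+O(L^2/D)$ times the standard Gaussian density, and $\mathbb P(|x|^2>C_0L/2)\le e^{-20L}$. Consequently:*

1. *$1-\Phi(t_e)=(1+O(L^2/d))q_e$ and $t_e=z_e+O(L^2/d)$.*
2. *Given a typical $r_l$, the density of $x_l$ is $1+O(L^{-2})$ times the standard Gaussian density on $|x_l|^2\le C_0L$. The remaining mass is at most $e^{-20L}$.*

*Proof.* For $v\in\{1,2\}$ coordinates, the density is

$$(1+O(1/D))\,(2\pi)^{-v/2}\big(1-|x|^2/D\big)^{(D-v-2)/2}.$$

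Expanding the logarithm gives the density estimate. For $v=2$, we have $\mathbb P(|x|^2>u)=(1-u/D)^{(D-2)/2}\le e^{-u/3}$, which also bounds the tail for $v=1$.

Since $q_e\ge e^{-4L}$, integration gives the first part of (1). The second follows because the Gaussian hazard rate is bounded below on $[0,\infty)$. For (2), take $D=m$ and rescale by $r_l\sqrt{d/m}=1+O(L^{-3})$. ∎

**Proposition A.5.** *Let $x$ be uniform on a circle of radius $r$ about the origin. Let $u,v$ be unit vectors at angle $\alpha\in(0,\pi)$, and let $t,t'\ge0$. Define $c$ by $\langle c,u\rangle=t$ and $\langle c,v\rangle=t'$. Then $\mathbb P(\langle x,u\rangle\ge t,\ \langle x,v\rangle\ge t')$ is Lipschitz in $\alpha$, with derivative $-(2\pi)^{-1}\mathbf 1\{|c|<r\}$ almost everywhere.*

*Proof.* The two events are arcs, each at most a half-circle. Their overlap decreases at unit angular speed when their endpoints interlace, and is constant when they are disjoint or nested. The endpoints interlace exactly when the two boundary lines cross inside the circle. ∎

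The marginal probabilities are fixed, so the other three cells change by the same amount up to sign. This is a circular form of Plackett's identity for the bivariate normal law.

**Proposition A.6.** *In Step 2 of the proof of Lemma A.3, $h'\lesssim\sum_{l,l'\in C}\psi_{ll'}$.*

*Proof.* If there are no $j$-arcs or no $k$-arcs, then $h'=0$. Otherwise the $j$-endpoints divide the circle of rotations into intervals $I$, and the $k$-endpoints divide it into intervals $I'$. The observations are determined by the pair $(I,I')$ containing the rotation. If $\lambda_s$ is the length of the intersection of $I$ with the shifted $I'$, then

$$h'\le\sum_{I,I'}\big(\sqrt{\lambda_s}-\sqrt{\lambda_0}\big)^2,\qquad|\lambda_s-\lambda_0|\le\delta.$$

Suppose $\lambda_s\ne\lambda_0$. At some intermediate shift, the intersection has a component bounded by an endpoint of $I$ and an endpoint of $I'$. If these endpoints are at distance $g$ when $s=0$, then $\lambda_0\ge g-2\delta$. The corresponding term is at most

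$$\min(\delta,\ \delta^2/\lambda_0)\lesssim\delta^2/(\delta+g).$$

Each pair of endpoints is used by at most four pairs of intervals, and each pair $(l,l')$ supplies at most four pairs of endpoints. ∎

**Proposition A.7.** *Given typical radii, $\mathbb P(l\text{ is }j\text{-active})\le\Pi q_{jl}$, and likewise for $k$. For $l\ne l'$,*

$$\mathbb E\psi_{ll'}\le\frac\Pi d\,q_{jl}q_{kl'},\qquad\mathbb E\psi_{ll}\le\frac\Pi d\min(q_{jl},q_{kl}),\qquad\mathbb E\psi_l^*\le\frac\Pi d\,q_{jl}q_{kl}.$$

*Proof.* By Proposition A.4 and (A.1), $\mathbb P(|x_l|>t_{jl})\lesssim e^{-t_{jl}^2/2}\le\Pi q_{jl}$.

For $l\ne l'$, the vectors $x_l$ and $x_{l'}$ are independent and rotation invariant. Given their lengths, each difference of endpoints is uniform on the circle. When $l$ is $j$-active and $l'$ is $k$-active, the conditional mean of $\psi_{ll'}$ is therefore $O(\delta^2\log(1/\delta))\le\Pi/d$. This proves the first bound.

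For a single node, put $V=|x_l|^2$ and $V_*=t_{jl}^2+t_{kl}^2$. The half-widths $\alpha,\alpha'$ of its two arcs satisfy $\cos\alpha=t_{jl}/\sqrt V$ and $\cos\alpha'=t_{kl}/\sqrt V$. The differences of endpoints are $\pm\pi/2\pm\alpha\pm\alpha'$, so

$$g_{ll}\ge\min_\pm|\cos(\alpha\pm\alpha')|\ge|\cos(\alpha+\alpha')\cos(\alpha-\alpha')|=|1-V_*/V|.$$

The density of $V$ is $O(e^{-V/2})$ on $[0,C_0L]$. Thus, for any $u$,

$$\mathbb E\big[\psi_{ll}\mathbf 1\{V>u\}\big]\lesssim e^{-u/2}\int_0^{C_0L}\frac{\delta^2\,dV}{\delta+|V-V_*|/(C_0L)}+e^{-20L}\le\frac\Pi d\,e^{-u/2}+e^{-20L}.$$

Take $u=\max(t_{jl}^2,t_{kl}^2)$ for the second bound and $u=V_*-1$ for the third. The last term is absorbed because $q_{jl}q_{kl}/d\ge e^{-9L}$ whenever $q_{jl}q_{kl}>0$. ∎
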